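\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\hU}{\widehat{U}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ma}{Ma}

\title[Zero entropy optimization in any dimension]{Entropy of optimizing measures over real analytic expanding maps in any dimension}
\author{Claude}
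\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a real analytic expanding map of a closed manifold of any dimension, we prove that every real analytic potential has a maximizing measure of zero entropy. All of its maximizing measures have zero entropy unless the Mather set contains a homogeneous subset of positive dimension, such as a subtorus. On a torus with totally irreducible linear part, this exception occurs only for potentials cohomologous to a constant, which extends the theorem of Gao and Shen for the circle. The main step shows that analytic relations satisfied by unstable conditional measures do not depend on the past. We give applications to the cohomological equation and to generic smooth potentials.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a continuous self-map of a compact metric space $M$ and let $f:M\to\R$ be continuous. \emph{Ergodic optimization} studies the $T$-invariant Borel probability measures $\mu$ which attain
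\[
\beta(f)=\sup_\mu\int f\dif\mu .
\]
These are the \emph{maximizing measures} of $f$. The closure of the union of their supports is the \emph{Mather set} $\Ma(f)$. A measure is \emph{optimizing} if it is maximizing for $f$ or for $-f$. See \cite{Jen06,Boc18,Jen19} for surveys.

Since the work of Hunt and Ott \cite{HO96} and Yuan and Hunt \cite{YH99}, maximizing measures of regular potentials over hyperbolic systems have been expected to be simple. For expanding maps and generic Lipschitz potentials, Morris \cite{Mor08} obtained zero entropy and Contreras \cite{Con16} obtained periodicity. The $C^1$ topology is treated in \cite{HLMXZ}, and prevalent Lipschitz potentials over subshifts of finite type in \cite{HKL26}.

For real analytic potentials one can hope to dispense with genericity. Bousch \cite{Bou00} showed that, over the doubling map, trigonometric polynomials of degree one are maximized by Sturmian measures. Jenkinson \cite[Problem~3.12]{Jen06} asked whether a measure of positive entropy can be the unique maximizing measure of a real analytic function. Gao and Shen \cite{GS24} answered this: over a real analytic expanding circle map, a real analytic $f$ is either analytically cohomologous to a constant or has only optimizing measures of zero entropy. Their theorem is an ingredient of the proof of typical periodic optimization on the circle in \cite{GSZ25}. Recently B.~Gao and R.~Gao \cite{GG26} strengthened it for linear circle maps, and Bianchi, Huang, Li and Sun \cite{BHLS26} proved an analogue for the Lyapunov exponent of a hyperbolic rational map. These results all concern one real or one complex variable.

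We treat all real analytic expanding maps of closed manifolds. Here the dichotomy has to be modified, because $f$ may attain its maximum along an invariant subtorus. We shall see that every exception is of a similar nature.

To make this precise, we recall the theorem of Shub and Gromov \cite{Shu69,Gro81} (see also \cite{Dek12}). Let $T$ be an expanding map of a closed connected manifold $M$. The universal cover of $M$ can be identified, as a topological space, with a simply connected nilpotent Lie group $N$ so that:
\begin{itemize}
\item a lift of $T$ is an automorphism $A$ of $N$ all of whose eigenvalues have modulus greater than $1$;
\item a subgroup of finite index in the deck group consists of the left translations by a cocompact lattice $\Gamma$ with $A(\Gamma)\subset\Gamma$.
\end{itemize}
Let $\pi:N\to M$ be the projection. A \emph{homogeneous subset} of $M$ is a set $\pi(xL)$, where $x\in N$, $L$ is a closed connected subgroup of $N$, and the image of $xL$ in $\Gamma\backslash N$ is compact. Its dimension is $\dim L$. If $M$ is a torus, we take $N=\R^D$ and $\Gamma=\Z^D$, the whole deck group. Then $A$ is the matrix induced by $T$ on the fundamental group, and the homogeneous subsets are the translates of subtori in the coordinates which linearize $T$.

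\begin{maintheorem}
Let $T$ be a real analytic expanding map of a closed connected real analytic manifold $M$, and let $f:M\to\R$ be real analytic.
\begin{enumerate}
\item The function $f$ has an ergodic maximizing measure of zero entropy.
\item Exactly one of the following holds:
\begin{itemize}
\item $\Ma(f)$ contains a homogeneous subset of positive dimension;
\item every maximizing measure of $f$ has zero entropy.
\end{itemize}
The second alternative holds if and only if $\Ma(f)$ is totally disconnected.
\item For every ergodic maximizing measure $\mu$, there are an ergodic system $(\Theta,P,\sigma)$ of zero entropy and measurable families of probability measures $\mu_\theta$ and homogeneous subsets $Y_\theta$ such that $\mu=\int\mu_\theta\dif P(\theta)$ and, for a.e.\ $\theta$,
\[
T_*\mu_\theta=\mu_{\sigma\theta},\qquad T(Y_\theta)=Y_{\sigma\theta},\qquad \supp\mu_\theta\subset Y_\theta\subset\Ma(f).
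\]
\end{enumerate}
\end{maintheorem}

By (1), Jenkinson's question has a negative answer for every real analytic expanding map of a closed manifold. No conformality, linearity or irreducibility is assumed.

The key ingredient is a coincidence result, Theorem~\ref{thm:coin}. Code the dynamics by a shift and fix an ergodic measure. Each past $\bi$ determines a conditional measure on the universal cover, with support $S_\bi$. Choose two pasts $\bi,\bj$ independently, given a common future. The theorem says that, almost surely, $S_\bi$ and $S_\bj$ satisfy the same analytic equations. Together with a sub-action, this yields closed sets $Z(\bi)\supset S_\bi$, consisting of points with maximizing orbits, such that $Z(\bi)=Z(\bj)$. Seen from a typical point, $Z(\bi)$ is then measurable with respect to the Pinsker algebra. Hence it looks the same from almost all points of $S_\bi$, so it is invariant under a subgroup of $N$. The orbit closures of this subgroup are the sets $Y_\theta$.

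Several ideas come from earlier work. The analytic functions attached to pasts, and their comparison with a sub-action, are as in \cite{GS24}. Playing an entropy count for two conditionally independent pasts against a sublevel set estimate is done in one variable in \cite[\S\S2--3]{GG26} and \cite[\S3]{BHLS26}. In several variables, a measure of positive entropy may be carried by an analytic hypersurface. We therefore need a different sublevel estimate, Proposition~\ref{prop:sub}, and the count produces structure instead of a contradiction. Lemma~\ref{lem:disc} uses a minimal dimension argument in the style of Furstenberg \cite{Fur63}. The use of the Pinsker algebra to produce an invariance group is familiar from measure rigidity \cite{KS96}.

We now state three applications. An integer matrix is \emph{totally irreducible} if all its positive powers have characteristic polynomials irreducible over $\mathbb{Q}$. This is automatic in dimension one, so the first application contains the Main Theorem of \cite{GS24}.

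\begin{thm}\label{thm:torus}
Let $T$ be a real analytic expanding map of a torus with $A$ totally irreducible, and let $f$ be real analytic. Then
\begin{itemize}
\item either $f=g\circ T-g+c$ with $g$ real analytic and $c$ constant;
\item or every optimizing measure of $f$ has zero entropy.
\end{itemize}
If $T$ is linear and $A$ is not totally irreducible, this dichotomy fails for some trigonometric polynomial.
\end{thm}

The next theorem was proved for $x\mapsto dx \bmod 1$ in \cite{GG26}.

\begin{thm}\label{thm:livsic}
Let $T$ be a real analytic expanding map of a torus with $A$ totally irreducible, and let $f$ be real analytic. Suppose that $f=u\circ T-u+c$ on a compact invariant set of positive topological entropy, with $u$ H\"older and $c$ constant. Then $f$ is real analytically cohomologous to a constant on the whole torus.
\end{thm}

\begin{thm}\label{thm:generic}
Let $T$ be as in the Main Theorem and let $r\in\{0,1,\dots,\infty\}$. Then the functions all of whose optimizing measures have zero entropy form a residual subset of $C^r(M)$.
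\end{thm}

Theorem~\ref{thm:generic} was known for $r\le1$ \cite{Bre08,HLMXZ} and on the circle \cite{GS24}.

Two questions are left open. Homogeneous subsets are defined through a topological conjugacy, and for nonlinear $T$ we do not show that they can be chosen analytic. Also, our method does not cover Anosov diffeomorphisms.

In \S\ref{sec:coin} we prove the coincidence result. The Main Theorem is proved in \S\ref{sec:main}, and the three applications in \S\ref{sec:app}. From now on, ``analytic'' means real analytic.

\section{A coincidence result}\label{sec:coin}

\subsection{Statement of result}
Let $X$ be a connected analytic manifold of dimension $D$ with a complete Riemannian metric. Let $\tau_1,\dots,\tau_k$ be analytic diffeomorphisms of $X$ whose derivatives have norm at most $\rho<1$.

Write a point of $\Sigma=\{1,\dots,k\}^\Z$ as $\omega=(\bi,\bs)$, with \emph{past} $\bi=\cdots i_{-1}i_0$ and \emph{future} $\bs=s_1s_2\cdots$. The shift is $\sigma(\bi,\bs)=(\bi s_1,s_2s_3\cdots)$. Put $\bs|n=s_1\cdots s_n$. For a word $v=v_1\cdots v_n$, let $[v]$ be the set of futures beginning with $v$, and let $\tau_v=\tau_{v_1}\circ\cdots\circ\tau_{v_n}$. The limit
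\[
\xi(\bs)=\lim_{n\to\infty}\tau_{\bs|n}(x)
\]
does not depend on $x\in X$. The map $\xi$ is continuous, and we denote its compact image by $\Omega$.

Fix an ergodic $\sigma$-invariant probability measure $\nu$, and denote its marginals on pasts and futures by $\nu$ as well. Let $\nu_\bi$ be the conditional law of the future given the past, and $\nu^\bs$ that of the past given the future. After discarding a null set of pasts, the following holds whenever $\nu_\bi[v]>0$: the past $\bi v$ is not discarded, and $\nu_{\bi v}$ is obtained from $\nu_\bi$ by conditioning on $[v]$ and deleting $v$. Put
\[
m_\bi=\xi_*\nu_\bi,\qquad S_\bi=\supp m_\bi=\xi(\supp\nu_\bi).
\]
Then
\begin{equation}\label{eq:nest}
\tau_v(S_{\bi v})=\xi([v]\cap\supp\nu_\bi)\subset S_\bi\qquad\text{whenever }\nu_\bi[v]>0 .
\end{equation}
Let $\PP$ be the law of a triple $(\bi,\bs,\bj)$ in which $\bs$ has law $\nu$ and, given $\bs$, the pasts $\bi$ and $\bj$ are independent with law $\nu^\bs$.

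\begin{thm}[Coincidence]\label{thm:coin}
In the setting above, the following hold.
\begin{enumerate}
\item For a.e.\ $\bi$, every analytic function on $X$ which vanishes on a set of positive $m_\bi$-measure vanishes on $S_\bi$.
\item Let $u:\Omega\to\R$ be H\"older. Suppose that for a.e.\ $\bi$, some analytic function on $X$ equals $u$ on $S_\bi$. Then for $\PP$-a.e.\ $(\bi,\bs,\bj)$, every analytic function on $X$ which equals $u$ on $S_\bj$ also equals $u$ on $S_\bi$.
\end{enumerate}
\end{thm}

Several sets below are defined by a Borel condition preceded by a quantifier over analytic maps or bounded holomorphic functions. Such maps form Borel subsets of Polish spaces of smooth maps. The sets in question are therefore Suslin or co-Suslin, hence measurable for every completed Borel probability measure. We use this without further comment.

\subsection{Analytic discs}
A \emph{$d$-disc} is the image of a closed ball of $\R^d$ under an analytic embedding into $X$ defined on a neighborhood of that ball. A $0$-disc is a point.

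\begin{lem}\label{lem:disc}
There is an integer $d$ such that for a.e.\ $\bi$:
\begin{enumerate}
\item[(a)] if an analytic function on a $d$-disc vanishes on a set of positive $m_\bi$-measure, then it vanishes on the whole disc;
\item[(b)] $\sup\{m_\bi(Q):Q\text{ is a $d$-disc}\}=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a_d(\bi)$ be the supremum in (b). Since $a_D>0$, there is a least $d$ such that $a_d>0$ on a set of positive measure.

Assertion (a) is trivial if $d=0$. Let $d\ge1$, and let $\varphi\not\equiv0$ be analytic on a $d$-disc. At each zero of $\varphi$, some partial derivative of $\varphi$, possibly of order zero, vanishes and has nonzero gradient. So the zeros are covered by countably many $(d-1)$-discs. For a.e.\ $\bi$ all such discs are $m_\bi$-null, which proves (a).

Let $Q$ be a $d$-disc with $m_\bi(Q)>0$. By martingale convergence, for $\nu_\bi$-a.e.\ $\bs\in\xi^{-1}(Q)$,
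\[
m_{\bi(\bs|n)}\big(\tau_{\bs|n}^{-1}(Q)\big)=\nu_\bi\big(\xi^{-1}(Q)\,\big|\,[\bs|n]\big)\longrightarrow1 .
\]
Each $\tau_{\bs|n}^{-1}(Q)$ is a $d$-disc. Thus $a_d\circ\sigma^n\to1$ on a set of positive $\nu$-measure. The ergodic theorem gives $\int a_d\dif\nu=1$, which proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coin}(1)]
Suppose that $m_\bi\{\varphi=0\}>\eta>0$. Choose a $d$-disc $Q$ with $m_\bi(Q)>1-\eta$. By (a), $\varphi$ vanishes on $Q$. Letting $\eta\to0$ shows that $\varphi=0$ holds $m_\bi$-a.e., hence on $S_\bi$.
\end{proof}

\subsection{Sublevel sets}\label{ss:sub}
Let $U\subset X$ be an open ball so large that $\tau_a(\overline U)\subset U$ for all $a$. Then $\Omega\subset U$. A high iterate of $\tau_1$ sends $\overline U$ into a chart around the fixed point of $\tau_1$. We may therefore identify a neighborhood of $\overline U$ analytically with an open subset of $\R^D$. For small $r>0$ put
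\[
\hU=\{x+\sqrt{-1}\,y:\ x\in U,\ |y|_x<r\}\subset\mathbb{C}^D,
\]
where $|\cdot|_x$ is the Riemannian norm at $x$. By Taylor's formula, if $r$ is small enough, then each $\tau_a$ extends holomorphically and maps the closure of $\hU$ into $\hU$. It also uniformly contracts the Hermitian metric given at $x+\sqrt{-1}\,y$ by the complexification of $|\cdot|_x$. In particular, $\diam\tau_v(\hU)$ decays exponentially with the length of $v$.

Fix such a $\hU$. Let $H^\infty$ be the space of bounded holomorphic functions on $\hU$, with the supremum norm. Let $\cA$ be the space of analytic functions on $X$ whose restrictions to $U$ extend holomorphically to a neighborhood of the closure of $\hU$. For a past $\bi$, define a seminorm on $H^\infty$ by
\[
\|\psi\|_\bi=\inf\{\|\psi-\varphi\|_\infty:\ \varphi\in H^\infty,\ \varphi=0\text{ on }S_\bi\}.
\]
By Cauchy's estimates there is a constant $C_0$, independent of $\bi$ and $\psi$, such that
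\begin{equation}\label{eq:lip}
\sup_{S_\bi}|\psi|\le\|\psi\|_\bi,\qquad \operatorname{Lip}(\psi|_{S_\bi})\le C_0\|\psi\|_\bi .
\end{equation}
By \eqref{eq:nest}, for every letter $a$ with $\nu_\bi[a]>0$,
\begin{equation}\label{eq:mono}
\|\psi\circ\tau_a\|_{\bi a}\le\|\psi\|_\bi .
\end{equation}

\begin{lem}\label{lem:montel}
For every past $\bi$ and every $\Lambda>1$ there is $\delta>0$ with the following property. If $\psi\in H^\infty$, $\nu_\bi[a]>0$ and $\|\psi\circ\tau_a\|_{\bi a}\ge\Lambda^{-1}\|\psi\|_\bi$, then $\int|\psi|\dif m_\bi\ge\delta\|\psi\|_\bi$.
\end{lem}

\begin{proof}
Otherwise there are a letter $a$ with $\nu_\bi[a]>0$ and functions $\psi_n$ such that
\[
\|\psi_n\|_\bi=1,\qquad\|\psi_n\circ\tau_a\|_{\bi a}\ge\Lambda^{-1},\qquad\int|\psi_n|\dif m_\bi\to0 .
\]
Subtracting a function which vanishes on $S_\bi$ changes none of these quantities, so we may assume $\|\psi_n\|_\infty\le2$. By Montel's theorem we may also assume that $\psi_n\to\psi$ locally uniformly in $\hU$. The limit vanishes on $S_\bi$, so $\psi\circ\tau_a$ vanishes on $S_{\bi a}$. Hence $\|\psi_n\circ\tau_a\|_{\bi a}\le\sup_{\tau_a(\hU)}|\psi_n-\psi|\to0$, a contradiction.
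\end{proof}

For each integer $\Lambda\ge2$, fix $\delta_\Lambda\in(0,1)$ and a Borel set $E_\Lambda$ of pasts, with $\nu(E_\Lambda)>3/4$, on which the lemma holds with $\delta=\delta_\Lambda$.

\begin{prop}\label{prop:sub}
For a.e.\ $\bi$ and every $\eta\in(0,1)$, there is a Borel set $G\subset\supp\nu_\bi$ with $\nu_\bi(G)>1-\eta$ and the following property. If $\psi_0\in\cA$ does not vanish identically on $S_\bi$, then there are $\varepsilon,\kappa>0$ such that
\[
\nu_\bi\{\bs\in G:|\psi(\xi(\bs))|\le t\}\le t^\kappa
\]
for all $t\in(0,\varepsilon)$ and all $\psi\in H^\infty$ with $\|\psi-\psi_0\|_\infty<\varepsilon$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:disc}, there is a $d$-disc $Q$ with $m_\bi(Q)>1-\eta$. Let $\gamma$ be its parametrization. By the ergodic theorem and Egorov's theorem, for a.e.\ $\bi$ we can choose $G\subset\xi^{-1}(Q)$, with $\nu_\bi(G)>1-\eta$, such that:
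\begin{enumerate}
\item[(G1)] $\nu_\bi([\bs|n]\cap\xi^{-1}(Q))>0$ for all $\bs\in G$ and all $n$;
\item[(G2)] for each $\Lambda$ there is $n_\Lambda$ such that, for all $\bs\in G$ and $n\ge n_\Lambda$, we have $\bi(\bs|l)\in E_\Lambda$ for at least $3n/4$ of the times $0\le l<n$.
\end{enumerate}
Let $\psi_0$ and $\psi$ be as in the statement. For words with $\nu_\bi[v]>0$ put
\[
b(v)=\|\psi\circ\tau_v\|_{\bi v}.
\]
The constants below do not depend on $\psi$, $\bs$ or $n$.

\smallskip
\emph{Step 1. If $\varepsilon$ is small, there is $C>0$ such that}
\begin{equation}\label{eq:lower}
e^{-C(n+1)}\le b(\bs|n)\le e^C\qquad(\bs\in G,\ n\ge0).
\end{equation}
The upper bound is clear. By Theorem~\ref{thm:coin}(1), $\psi_0$ does not vanish identically on $Q$. So there is an integer $q$ such that the $q$-jet of $\psi_0\circ\gamma$ is nonzero at every point of the compact set $\gamma^{-1}(Q\cap\Omega)$. If $\varepsilon$ is small, the $q$-jet of $\psi\circ\gamma$ is bounded away from zero on this set, and its derivatives of order $q+1$ are bounded nearby. Taylor's formula gives $c_1,r_1>0$ such that
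\begin{equation}\label{eq:taylor}
\sup_{|z'-z|\le r'}|\psi(\gamma(z'))|\ge c_1(r')^q\qquad(z\in\gamma^{-1}(Q\cap\Omega),\ 0<r'\le r_1).
\end{equation}

Let $\bs\in G$, $v=\bs|n$ and $\xi(\bs)=\gamma(z)$. The derivatives of the maps $\tau_a^{-1}$ are bounded on $U$ by some $R>1$, and $\Omega$ is a compact subset of $U$. Hence, for a small constant $c_2\le r_1$, the $d$-disc
\[
Q_n=\gamma\big(\{z':|z'-z|\le c_2R^{-n}\}\big)
\]
is contained in $\tau_v(U)$.

Suppose that $\varphi\in H^\infty$ vanishes on $S_{\bi v}$. Then $\varphi\circ\tau_v^{-1}$ is analytic on $Q_n$ and vanishes on $Q_n\cap\tau_v(S_{\bi v})$. For large $n'$, the map $\xi$ sends $[\bs|n']\cap\xi^{-1}(Q)$ into $Q_n$. So $Q_n\cap\tau_v(S_{\bi v})$ has positive $m_\bi$-measure, by (G1) and \eqref{eq:nest}. Lemma~\ref{lem:disc}(a), applied to the real and imaginary parts, shows that $\varphi\circ\tau_v^{-1}=0$ on $Q_n$. Therefore $\|\psi\circ\tau_v-\varphi\|_\infty\ge\sup_{Q_n}|\psi|$. Taking the infimum over $\varphi$ and using \eqref{eq:taylor}, we obtain \eqref{eq:lower}.

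\smallskip
\emph{Step 2. At many scales, $\psi$ is large on a definite part of the measure.}
Fix an integer $\Lambda\ge e^{12C}$, put $\delta=\delta_\Lambda$, and let $n\ge\max(n_\Lambda,1)$. Call a word $v$ \emph{good} if
\[
\nu_\bi[v]>0,\qquad b(v)\ge e^{-Cn},\qquad\int|\psi\circ\tau_v|\dif m_{\bi v}\ge\delta\,b(v).
\]
Let $\bs\in G$. The ratios $b(\bs|l)/b(\bs|(l+1))$, $0\le l<n$, are at least $1$ by \eqref{eq:mono}. Their product is at most $e^{3Cn}$ by \eqref{eq:lower}. So at most $n/4$ of them exceed $\Lambda$. By (G2) and the choice of $E_\Lambda$, at least $n/2$ of the words $\bs|l$, $0\le l<n$, are good.

Put
\[
J=\{\bs\in\supp\nu_\bi:|\psi(\xi(\bs))|<\tfrac14\delta e^{-Cn}\},
\]
and fix $\ell\ge1$ with $C_0\rho^\ell\diam\Omega\le\delta/4$. Let $v$ be good. Since $|\psi\circ\tau_v|\le b(v)$ on $S_{\bi v}$, we have $|\psi\circ\tau_v|\ge\delta b(v)/2$ on a set of $m_{\bi v}$-measure at least $\delta/2$. By \eqref{eq:lip}, the oscillation of $\psi\circ\tau_v\circ\xi$ on $[v']\cap\supp\nu_{\bi v}$ is at most $\delta b(v)/4$ for each word $v'$ of length $\ell$. Consequently,
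\begin{equation}\label{eq:porous}
\sum_{|v'|=\ell,\ [vv']\cap J\ne\emptyset}\nu_\bi[vv']\le(1-\delta/2)\,\nu_\bi[v].
\end{equation}

\smallskip
\emph{Step 3. Iteration.}
For a future $\bs$, let $l_1$ be the first $l$ such that $\bs|l$ is good. Let $l_{m+1}$ be the first such $l\ge l_m+\ell$. Let $J_m$ be the set of futures for which $l_m$ exists and $[\bs|(l_m+\ell)]$ meets $J$. These sets decrease. The part of $J_m$ on which $l_{m+1}$ exists is a disjoint union of the cylinders $[\bs|l_{m+1}]$, and \eqref{eq:porous} applies to each of them. It follows that $\nu_\bi(J_m)\le(1-\delta/2)^m$.

By Step 2, $G\cap J\subset J_m$ for $m=\lceil n/(2\ell)\rceil$. Thus, for all large $n$,
\[
\nu_\bi\{\bs\in G:|\psi(\xi(\bs))|<\tfrac14\delta e^{-Cn}\}\le(1-\delta/2)^{n/(2\ell)}.
\]
The proposition follows after decreasing $\varepsilon$.
\end{proof}

\subsection{Overlap of conditional measures}
The next lemma says that the conditional measures of two pasts with a common future cannot have exponentially small overlap.

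\begin{lem}\label{lem:overlap}
Let $B$ be a measurable set of pasts. For a.e.\ $\bi$, the following holds for every Borel set $G$ of futures. If
\[
o_n:=\sup_{\bj\in B}\nu_\bi\{\bs\in G:\nu_\bj[\bs|n]>0\}
\]
tends to zero exponentially fast, then $\nu^\bs(B)=0$ for $\nu_\bi$-a.e.\ $\bs\in G$.
\end{lem}

\begin{proof}
Let $h$ be the entropy of $\nu$. By the Shannon--McMillan--Breiman theorem, $-\frac1n\log\nu[\bs|n]\to h$ a.e. Also $-\log\nu_\bj[\bs|n]$ is the $n$-th Birkhoff sum of the function $(\bj,\bs)\mapsto-\log\nu_\bj[s_1]$, whose integral is $h$. So there are $\varepsilon_n\to0$ such that the sets
\[
C_n=\{(\bj,\bs):\nu_\bj[\bs|n]>e^{\varepsilon_nn}\nu[\bs|n]\}
\]
satisfy $\nu(C_n)\to0$. Along a subsequence, $\nu(C_n\mid[\bs|n])\to0$ for a.e.\ $\bs$. By martingale convergence, $\nu(B\mid[\bs|n])\to\nu^\bs(B)$ for a.e.\ $\bs$. For a.e.\ $\bi$, both limits hold $\nu_\bi$-a.e. Fix such an $\bi$.

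For a word $v$ of length $n$ with $\nu[v]>0$,
\[
\nu(B\mid[v])=\int_B\frac{\nu_\bj[v]}{\nu[v]}\dif\nu(\bj)\le\nu(C_n\mid[v])+e^{\varepsilon_nn}\,\nu\{\bj\in B:\nu_\bj[v]>0\}.
\]
Put $v=\bs|n$ and integrate over $G$ with respect to $\nu_\bi$. By Fubini's theorem, the last term contributes at most $e^{\varepsilon_nn}o_n$, which tends to zero. Passing to the limit along the subsequence gives $\int_G\nu^\bs(B)\dif\nu_\bi(\bs)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coin}(2)]
Any two analytic functions on $X$ belong to $\cA$ if the width $r$ of $\hU$ is small enough. Letting $r$ run through a sequence tending to zero, we see that it suffices to fix $\hU$ and prove the following for $\PP$-a.e.\ $(\bi,\bs,\bj)$: if $\varphi,\varphi'\in\cA$, $\varphi=u$ on $S_\bi$ and $\varphi'=u$ on $S_\bj$, then $\varphi'=u$ on $S_\bi$.

The closure of $\cA$ in $H^\infty$ is separable, since its elements are uniformly continuous. Fix a countable base of balls in it. For each such ball $\cU$ let
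\[
B(\cU)=\{\bj:\text{some element of $\cU$ equals $u$ on }S_\bj\}.
\]
Fix a past $\bi$ for which Proposition~\ref{prop:sub} holds, and for which Lemma~\ref{lem:overlap} holds for all the sets $B(\cU)$. Suppose that $\varphi\in\cA$ equals $u$ on $S_\bi$. Given $\eta$, let $G$ be the set from Proposition~\ref{prop:sub}. Call $\cU$ \emph{negligible} if $\nu^\bs(B(\cU))=0$ for $\nu_\bi$-a.e.\ $\bs\in G$.

We claim that every $\varphi'\in\cA$ which differs from $u$ somewhere on $S_\bi$ lies in a negligible ball. Let $\varepsilon,\kappa$ be given by Proposition~\ref{prop:sub} for $\psi_0=\varphi'-\varphi$. Choose a ball $\cU\ni\varphi'$ of the base with diameter less than $\varepsilon$. Let $\bj\in B(\cU)$, and let $\varphi''\in\cU$ equal $u$ on $S_\bj$.

If $\bs\in G$ and $\nu_\bj[\bs|n]>0$, then $x=\xi(\bs)\in S_\bi$ lies within $\rho^n\diam\Omega$ of a point $x'\in S_\bj$. Hence
\[
|\varphi''(x)-\varphi(x)|\le|\varphi''(x)-\varphi''(x')|+|u(x')-u(x)|\le C\rho^{\alpha n},
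\]
where $\alpha\in(0,1]$ is a H\"older exponent of $u$, and $C$ does not depend on $\bj$, $\bs$ or $n$. Proposition~\ref{prop:sub}, applied to $\psi=\varphi''-\varphi$, gives $o_n\le(C\rho^{\alpha n})^\kappa$ for large $n$. The claim now follows from Lemma~\ref{lem:overlap}.

There are only countably many negligible balls. So for $\nu_\bi$-a.e.\ $\bs\in G$ and $\nu^\bs$-a.e.\ $\bj$, we have $\bj\notin B(\cU)$ for every negligible $\cU$. For such $\bj$, the claim shows that each $\varphi'\in\cA$ which equals $u$ on $S_\bj$ equals $u$ on $S_\bi$. Letting $\eta\to0$ completes the proof.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

We may assume that $M=\Gamma\backslash N$. Indeed, $T$, $f$ and the analytic structure lift to this finite cover, and every ergodic measure has an ergodic lift. The covering map sends maximizing measures, the Mather set and homogeneous subsets to the corresponding objects on $M$. It does not increase entropy. So (1) and (3) descend to $M$, and we shall deduce (2) from (3) directly.

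The group $N$ now acts on $M$ on the right, and
\[
T(xw)=T(x)A(w)\qquad(x\in M,\ w\in N).
\]
We regard functions on $M$ as functions on $N$. We write $|w|$ for the distance from $w$ to the identity $e$ in a left-invariant Riemannian metric on the Lie group $N$ for which $A^{-1}$ is a contraction.

\subsection{Coding}\label{ss:coding}
Choose a Riemannian metric on $M$ in which $T$ expands all vectors by a factor of at least $\rho^{-1}>1$. Let $X$ be the space $N$ with the metric and the analytic structure lifted from $M$. This analytic structure need not be that of the Lie group, but $A$ and the left translations by $\Gamma$ are analytic diffeomorphisms of $X$.

Let $\gamma_1,\dots,\gamma_k$ represent the cosets in $A(\Gamma)\backslash\Gamma$, and put $\tau_a(x)=A^{-1}(\gamma_ax)$. These maps satisfy the assumptions of \S\ref{sec:coin}. Moreover,
\begin{equation}\label{eq:affine}
T^{-1}(\pi x)=\{\pi\tau_a(x):1\le a\le k\},\qquad(\tau_ax)^{-1}(\tau_ay)=A^{-1}(x^{-1}y).
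\end{equation}
The map $p(\bi,\bs)=\pi(\xi(\bs))$ satisfies $T\circ p=p\circ\sigma$. Its image is closed and contains all iterated preimages of each of its points, so $p$ is onto.

Throughout \S\S\ref{ss:coding}--\ref{ss:pinsker}, we fix an ergodic measure $\mu$, a H\"older function $u:M\to\R$ and a constant $c$ such that
\begin{equation}\label{eq:F}
F:=u\circ T-u+c-f\quad\text{vanishes $\mu$-a.e.}
\end{equation}
We also fix an ergodic measure $\nu$ on $\Sigma$ with $p_*\nu=\mu$.

For a past $\bi$, let $\tau_{\bi,n}=\tau_{i_{-n+1}}\circ\cdots\circ\tau_{i_0}$. As in \cite{GS24}, define
\[
h_\bi(x)=\sum_{n\ge1}\big(f(\tau_{\bi,n}x)-f(\tau_{\bi,n}e)\big).
\]
The series converges uniformly on a domain $\hU$ as in \S\ref{ss:sub}, and $U$ can be taken arbitrarily large. So $h_\bi$ is analytic on $X$. Define also the closed set
\[
K(\bi)=\{x\in X:\ F(A^nx)=0\text{ for all }n\ge0,\ \ F(\tau_{\bi,n}x)=0\text{ for all }n\ge1\}.
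\]
Then $K(\bi)=\tau_a(K(\bi a))$ for every letter $a$. Since $F\circ p\circ\sigma^n=0$ a.e.\ for all $n\in\Z$, we have $S_\bi\subset K(\bi)$ for a.e.\ $\bi$. For such $\bi$, the series in
\begin{equation}\label{eq:phi}
\varphi_\bi(x)=u(x)-\sum_{n\ge1}F(\tau_{\bi,n}x)
\end{equation}
converges everywhere, because $F$ is H\"older and all terms vanish at a point of $S_\bi$. By telescoping,
\[
u(x)-\sum_{n=1}^mF(\tau_{\bi,n}x)=u(\tau_{\bi,m}x)-mc+\sum_{n=1}^mf(\tau_{\bi,n}x).
\]
Subtracting the value at $e$ and letting $m\to\infty$, we get $\varphi_\bi=h_\bi+\varphi_\bi(e)$. Thus $\varphi_\bi$ is analytic on $X$ and equals $u$ on $S_\bi$.

\subsection{Admissible families}
We give the space of closed subsets of $N$ its usual standard Borel structure, generated by the conditions of meeting a given compact set.

\begin{defn}
A measurable family of closed sets $Z(\bi)\subset N$ is \emph{admissible} if for $\PP$-a.e.\ $(\bi,\bs,\bj)$,
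\[
S_\bi\subset Z(\bi),\qquad Z(\bi)=\tau_{s_1}(Z(\bi s_1)),\qquad Z(\bi)=Z(\bj).
\]
\end{defn}

Let $V(\bi)$ be the common zero set of all analytic functions on $X$ which vanish on $S_\bi$.

\begin{prop}\label{prop:adm}
The family $V$ is admissible, and $\varphi_\bi=\varphi_\bj$ on $V(\bi)$ for $\PP$-a.e.\ $(\bi,\bs,\bj)$. If $F\ge0$, then the family $V\cap K$ is admissible too.
\end{prop}

\begin{proof}
Taking sums of squares, we see that $V(\bi)$ misses a compact set $C$ if and only if some analytic function vanishes on $S_\bi$ and is positive on $C$. So $V$ is measurable. The same argument with $C\cap K(\bi)$ applies to $V\cap K$.

Let $\nu_\bi[a]>0$. By \eqref{eq:nest} and Theorem~\ref{thm:coin}(1), an analytic function $\varphi$ vanishes on $S_\bi$ if and only if $\varphi\circ\tau_a$ vanishes on $S_{\bi a}$. Hence $V(\bi)=\tau_a(V(\bi a))$.

Theorem~\ref{thm:coin}(2) applied to the zero function, together with the symmetry of $\PP$, gives $V(\bi)=V(\bj)$. Applied to $u$, it shows that $\varphi_\bi-\varphi_\bj$ vanishes on $S_\bi$, and hence on $V(\bi)$. By \eqref{eq:phi},
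\[
\sum_{n\ge1}F(\tau_{\bi,n}x)=\sum_{n\ge1}F(\tau_{\bj,n}x)\qquad\text{for all }x\in V(\bi)=V(\bj).
\]
If $F\ge0$, then all terms on one side vanish if and only if all terms on the other side do. So $V(\bi)\cap K(\bi)=V(\bj)\cap K(\bj)$. The other two conditions for $V\cap K$ hold because they hold for both $V$ and $K$.
\end{proof}

\subsection{The Pinsker algebra}\label{ss:pinsker}
We use two classical results.

\begin{itemize}
\item (Rokhlin--Sinai \cite{RS61}.) Modulo $\nu$-null sets, the tail $\sigma$-algebras of the past and of the future in $\Sigma$ both equal the Pinsker algebra $\Pi$. The factor defined by $\Pi$ has zero entropy.
\item (Orbit closures in nilmanifolds; see \cite{Lei05,Rat91}.) Let $W$ be a closed connected subgroup of $N$ and let $x\in\Gamma\backslash N$. Then $\overline{xW}=xL$ for a closed connected subgroup $L\supset W$. The set $xL$ carries an $L$-invariant probability measure, and this is its only $W$-invariant probability measure.
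\end{itemize}
In the second statement, $L$ is the identity component of the stabilizer of the set $xL$, so it is determined by that set.

\begin{prop}\label{prop:coset}
Let $Z$ be admissible. There are $\Pi$-measurable families of closed connected subgroups $W(\omega)\subset L(\omega)$ of $N$ and of compact sets $Y(\omega)\subset M$ such that, for a.e.\ $\omega=(\bi,\bs)$,
\begin{gather*}
\xi(\bs)W(\omega)\subset Z(\bi),\qquad Y(\omega)=\overline{p(\omega)W(\omega)}=p(\omega)L(\omega),\\
W(\sigma\omega)=A(W(\omega)),\qquad L(\sigma\omega)=A(L(\omega)),\qquad Y(\sigma\omega)=T(Y(\omega)).
\end{gather*}
If $\mu$ has positive entropy, then $\dim L(\omega)>0$ a.e.
\end{prop}

\begin{proof}
Given $\bs$, the random sets $Z(\bi)$ and $Z(\bj)$ are independent and almost surely equal. So $Z(\bi)$ agrees a.e.\ with a function of $\bs$. The same is then true of the translate
\[
Z^*(\omega)=\xi(\bs)^{-1}Z(\bi).
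\]
By \eqref{eq:affine}, $Z^*(\omega)=A^{-n}(Z^*(\sigma^n\omega))$ for all $n\ge0$. Hence $Z^*$ is measurable with respect to the tail of the future, which is $\Pi$. In particular, $Z^*$ agrees a.e.\ with a function of the past.

Let $W(\omega)=\{w\in N:wZ^*(\omega)=Z^*(\omega)\}$. This is a $\Pi$-measurable family of closed subgroups, and $W(\sigma\omega)=A(W(\omega))$. We have
\begin{equation}\label{eq:coset}
\xi(\bs)W(\omega)=\{x\in N:xZ^*(\omega)=Z(\bi)\}.
\end{equation}
Since $e\in Z^*(\omega)$, this coset is contained in $Z(\bi)$. The right-hand side of \eqref{eq:coset} shows that the coset is a function of the past.

Let $r(\omega)\in(0,\infty]$ be the infimum of $|w|$ over the elements of $W(\omega)$ outside its identity component. Then $r\circ\sigma\ge\lambda r$ for a constant $\lambda>1$. By Poincar\'e recurrence, $r=\infty$ a.e., so $W(\omega)$ is connected.

Let $Y(\omega)$ be the closure of the projection of \eqref{eq:coset} to $M$. It is a function of the past, and $Y(\omega)=T^n(Y(\sigma^{-n}\omega))$ for all $n\ge0$. So $Y$ is measurable with respect to the tail of the past, which is again $\Pi$. By the orbit closure theorem, $Y(\omega)=p(\omega)L(\omega)$. Since $L(\omega)$ is determined by $Y(\omega)$, it is $\Pi$-measurable and satisfies $L(\sigma\omega)=A(L(\omega))$.

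By ergodicity, $\dim L$ is a.e.\ constant. If it is zero, then $p$ is $\Pi$-measurable, and so $\mu$ has zero entropy.
\end{proof}

\subsection{Completion of the proof}\label{ss:completion}
By Ma\~n\'e's lemma (see \cite[Theorem~6.2]{Jen19}), there is a Lipschitz function $u$, called a \emph{sub-action}, such that
\[
F=u\circ T-u+\beta(f)-f\ge0 .
\]
An invariant measure is maximizing if and only if it is carried by $\{F=0\}$. In particular, $\Ma(f)\subset\{F=0\}$. Let $\mu$ be an ergodic maximizing measure. Then \eqref{eq:F} holds, and we apply Proposition~\ref{prop:coset} to the admissible family $Z=V\cap K$. Since $F$ vanishes on $K(\bi)$, it vanishes on $Y(\omega)$ for a.e.\ $\omega$.

\begin{proof}[Proof of (3)]
Let $\lambda_\omega$ be the unique $W(\omega)$-invariant probability measure on $Y(\omega)$. Its support is $Y(\omega)$. By uniqueness, it depends measurably on $\omega$ and satisfies $T_*\lambda_\omega=\lambda_{\sigma\omega}$. So $\int\lambda_\omega\dif\nu$ is an invariant measure carried by $\{F=0\}$, and hence it is maximizing. It follows that $Y(\omega)\subset\Ma(f)$ for a.e.\ $\omega$.

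Let $(\Theta,P,\sigma)$ be the Pinsker factor of $\nu$, and let $\nu=\int\nu_\theta\dif P$ be the disintegration over it. Since $Y$ is $\Pi$-measurable, it defines a family $Y_\theta$. This family and $\mu_\theta=p_*\nu_\theta$ have the required properties.
\end{proof}

\begin{proof}[Proof of (2)]
Suppose that some maximizing measure has positive entropy. By ergodic decomposition, we may take it ergodic and apply (3). If the sets $Y_\theta$ were a.e.\ points, this measure would be a factor of $P$ and would have zero entropy. So $\Ma(f)$ contains a homogeneous subset of positive dimension, and in particular is not totally disconnected.

Suppose instead that all maximizing measures have zero entropy. Every invariant measure on $\Ma(f)$ is maximizing. By the variational principle, $\Ma(f)$ is then covered by $e^{o(n)}$ Bowen balls of length $n$ and fixed small radius. These balls have diameter $O(\rho^n)$. So $\Ma(f)$ has box dimension zero and is totally disconnected.
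\end{proof}

\begin{proof}[Proof of (1)]
We construct an invariant $\Pi$-measurable section of the family $Y$. Each $Y(\omega)$ is a compact orbit of $L(\omega)$. So there are $R>0$ and a set $\Theta_0\in\Pi$ of positive measure such that, for $\omega\in\Theta_0$, any two points of $Y(\omega)$ differ by an element $l\in L(\omega)$ with $|l|\le R$.

Choose $y(\omega)\in Y(\omega)$ in a $\Pi$-measurable way on $\Theta_0$. Elsewhere put $y(\omega)=T^n(y(\sigma^{-n}\omega))$, where $n\ge1$ is minimal with $\sigma^{-n}\omega\in\Theta_0$. By measurable selection, there is a $\Pi$-measurable $l(\omega)\in L(\omega)$, equal to $e$ outside $\Theta_0$, such that
\[
y(\omega)=T(y(\sigma^{-1}\omega))\,l(\omega),\qquad|l(\omega)|\le R .
\]
The elements $A^{-n}(l(\sigma^n\omega))$ lie in $L(\omega)$ and tend to $e$ exponentially fast. Therefore
\[
\zeta(\omega)=y(\omega)\,A^{-1}(l(\sigma\omega))\,A^{-2}(l(\sigma^2\omega))\cdots
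\]
converges to a point of $Y(\omega)$. The map $\zeta$ is $\Pi$-measurable and satisfies $T\circ\zeta=\zeta\circ\sigma$. Thus $\zeta_*\nu$ is ergodic and has zero entropy. It is carried by $\{F=0\}$, so it is maximizing.
\end{proof}

\section{Proof of Theorems~\ref{thm:torus}, \ref{thm:livsic} and \ref{thm:generic}}\label{sec:app}

We begin with a remark on tori. Suppose that $M$ is a torus, that $A$ is totally irreducible, and that the measure $\mu$ in Proposition~\ref{prop:coset} has positive entropy. Then $L(\omega)$ is the smallest rational subspace of $\R^D$ containing $W(\omega)$, and it is nonzero. There are only countably many rational subspaces. By Poincar\'e recurrence, $L(\omega)$ is therefore invariant under a positive power of $A$. Hence
\begin{equation}\label{eq:full}
L(\omega)=\R^D\quad\text{for a.e. }\omega .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
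Replacing $f$ by $-f$ if necessary, suppose that an ergodic maximizing measure has positive entropy. In the notation of \S\ref{ss:completion}, \eqref{eq:full} gives $Y(\omega)=M$, so $F\equiv0$. By \eqref{eq:phi}, $u=\varphi_\bi$ is analytic. So the first alternative holds.

Now let $T$ be linear, and suppose that $A^q$ has a reducible characteristic polynomial. Then $T^q$ preserves a subtorus $H$ with $0<\dim H<D$. Let $B_l\subset\Z^D$ be a finite generating set of the annihilator of $T^l(H)$, and put
\[
f(x)=-\prod_{l=0}^{q-1}\ \sum_{\eta\in B_l}\big(1-\cos(2\pi\eta\cdot x)\big).
\]
Then $f\le0$, with equality exactly on $\bigcup_lT^l(H)$. The average of the Haar measures of these $q$ subtori is maximizing and has positive entropy. Lebesgue measure is not maximizing, so $f$ is not cohomologous to a constant.
\end{proof}

In Theorem~\ref{thm:livsic} the function $F$ need not have a sign. We replace the use of positivity by a version of the Fourier argument of \cite[\S2.3]{GS24}.

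\begin{proof}[Proof of Theorem~\ref{thm:livsic}]
Extend $u$ to a H\"older function on $M$. The invariant set carries an ergodic measure $\mu$ of positive entropy, and \eqref{eq:F} holds for it. The entropy of $\nu$ is the conditional entropy of $i_0$ given $\bs$, so $\PP(i_0\ne j_0)>0$. Apply Proposition~\ref{prop:coset} to $Z=V$, and use Proposition~\ref{prop:adm} and \eqref{eq:full}. We obtain pasts $\bi,\bj$ with $i_0\ne j_0$, a point $x\in\R^D$, and a subspace $W$ contained in no proper rational subspace, such that $h_\bi-h_\bj$ is constant on $x+W$.

Write $\mathrm{e}(t)=\exp(2\pi\sqrt{-1}\,t)$ and regard frequencies as row vectors. Let $\widehat f$ denote the Fourier coefficients of $f$ in the linear coordinates, extended by zero outside $\Z^D$. For any past $\mathbf{k}$, we have $\tau_{\mathbf{k},n}(y)=A^{-n}y+z_n(\mathbf{k})$, where $z_0=0$ and $Az_{n+1}\equiv z_n \bmod\Z^D$. For $w\in\R^D$, the series
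\[
\Delta_{\mathbf{k},w}(y):=h_{\mathbf{k}}(y+w)-h_{\mathbf{k}}(y)=\sum_{n\ge1}\big(f(\tau_{\mathbf{k},n}(y+w))-f(\tau_{\mathbf{k},n}y)\big)
\]
has terms $O(\rho^n)$, uniformly in $y\in\R^D$. So $\Delta_{\mathbf{k},w}$ is almost periodic with rational frequencies. Its Fourier--Bohr coefficient at $\eta\in\mathbb{Q}^D$ is
\[
(\mathrm{e}(\eta w)-1)\sum_{n\ge1}\widehat f(\eta A^n)\,\mathrm{e}(\eta A^nz_n(\mathbf{k})).
\]
This does not depend on $\mathbf{k}$ unless $\eta=qA^{-m}\notin\Z^D$ for some $q\in\Z^D$ and $m\ge1$. In that case it equals
\begin{equation}\label{eq:bohr}
(\mathrm{e}(\eta w)-1)\,\mathrm{e}(qz_m(\mathbf{k}))\,a(q),\qquad\text{where }a(q)=\sum_{n\in\Z}\widehat f(qA^n).
\end{equation}
Distinct rational frequencies have distinct restrictions to $W$. For $w\in W$, the functions $\Delta_{\bi,w}$ and $\Delta_{\bj,w}$ agree on $x+W$, so they have the same coefficients.

Suppose that $a(q)\ne0$ for some nonzero $q\in\Z^D$, and put $t_m=z_m(\bi)-z_m(\bj)$. For large $m$ we have $\eta=qA^{-m}\notin\Z^D$, and we can choose $w\in W$ with $\mathrm{e}(\eta w)\ne1$. Then \eqref{eq:bohr} gives $qt_m\in\Z$. The same holds with $q$ replaced by $qA,\dots,qA^{D-1}$, since $a(qA)=a(q)$. By irreducibility, these $D$ vectors are linearly independent. So $t_m \bmod\Z^D$ takes only finitely many values. As $At_{m+1}\equiv t_m$, some $t_m$ with $m\ge1$ is periodic under $A$ modulo $\Z^D$. But $A^mt_m\equiv0$, so $t_m\equiv0$ and hence $t_1\equiv0$. This contradicts $i_0\ne j_0$.

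Thus $a(q)=0$ for all $q\ne0$. So for every $w\in\R^D$, the function $\Delta_{\mathbf{k},w}$ is independent of $\mathbf{k}$. Hence so is the analytic function $h=h_{\mathbf{k}}$. For $\gamma\in\Z^D$, there is a past $\mathbf{k}'$ such that $\tau_{\mathbf{k},n}(y+\gamma)\equiv\tau_{\mathbf{k}',n}(y) \bmod\Z^D$ for all $n$ and $y$. Therefore $h(y+\gamma)-h(y)$ is constant, and $h$ is the sum of a periodic function and a linear form $\ell$.

By the definition of $h_{\mathbf{k}}$, the function $h-(f+h)\circ\tau_1$ is constant. So $h\circ A-h-f$ is constant. This forces $\ell\circ A=\ell$, and hence $\ell=0$. Thus $h$ descends to an analytic function on $M$, and $f-(h\circ T-h)$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
It suffices to treat maximizing measures. Let $\mathcal{H}(f)$ be the supremum of their entropies. The entropy map of $T$ is upper semi-continuous. Also, if $f_n\to f$ uniformly, then every limit of maximizing measures of $f_n$ is maximizing for $f$. So, as in \cite{Bre08,GS24}, $\mathcal{H}$ is upper semi-continuous, and $\{\mathcal{H}=0\}$ is a $G_\delta$ subset of $C^r(M)$.

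It remains to prove density. By the Morrey--Grauert theorem, $M$ embeds analytically in a cube $(-1,1)^m$. Let $E$ be the space of restrictions to $M$ of real power series with absolutely summable coefficients, with the quotient norm. It is a Banach space of analytic functions, continuously and densely embedded in $C^r(M)$ and in $C^0(M)$. By \cite[Theorem~3.2]{Jen06}, in any Banach space continuously and densely embedded in $C^0(M)$, the functions with a unique maximizing measure are dense. By part (1) of the Main Theorem, every such function in $E$ satisfies $\mathcal{H}=0$.
\end{proof}

\end{document}
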